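\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb,bm,url}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newenvironment{poc}{\begin{proof}[Proof of claim]}{\end{proof}}

\newcommand{\V}[1]{\bm{#1}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\tr}{{\mathsf T}}

\title{A superexponential lower bound for Erd\H{o}s's discrepancy version of the van der Waerden numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let \(N(k,\ell)\) be the least \(N\) such that every function \([N]\to\{-1,1\}\) has a sum of absolute value at least \(\ell\) on some \(k\)-term arithmetic progression. Erd\H{o}s asked whether \(N(k,\varepsilon k)\) grows at most exponentially in \(k\) for fixed \(\varepsilon>0\). The case \(\varepsilon=1\), which is the two-color van der Waerden number, was recently answered in the negative with the bound \(k^{\Omega(k)}\). We prove that \(N(k,\varepsilon k)\ge\exp\left(\Omega\left(\varepsilon^{4}k^{2}/\log k\right)\right)\) for large \(k\), so the answer is negative for every \(\varepsilon\). We also two-color the positive integers so that, for large \(d\), monochromatic progressions of difference \(d\) have length \(O(\sqrt{\log d\log\log d})\), improving Beck's bound \(O(\log d)\).
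\end{abstract}

\section{Introduction}

By a \(k\)-AP we mean a set \(\{a+jd:0\le j<k\}\) of integers with \(d\ge1\). For \(0<\ell\le k\), denote by \(N(k,\ell)\) the least \(N\) such that every \(\chi:[N]\to\{-1,1\}\) satisfies \(\left|\sum_{n\in P}\chi(n)\right|\ge\ell\) for some \(k\)-AP \(P\subseteq[N]\). Then \(N(k,k)\) is the two-color van der Waerden number \(W(k)\), and \(N(k,\ell)\le W(k)\). Erd\H{o}s asked whether for each \(0<\varepsilon\le1\) there is a constant \(C\) with
\begin{equation}\label{eq:erdos}
N(k,\varepsilon k)\le C^{k};
\end{equation}
see Erd\H{o}s and Graham~\cite{ErdosGraham} and \cite[Problem 176]{Bloom}.

For a long time, all known lower bounds were consistent with \eqref{eq:erdos}. Erd\H{o}s~\cite{Erdos1963} showed that \(N(k,\varepsilon k)\) is at least exponential, and a random coloring gives \(N(k,\ell)\ge\exp(\Omega(\ell^{2}/k))\) in general. Thus \eqref{eq:erdos} would say that random colorings are optimal up to the constant in the exponent. For \(\ell=k\), Berlekamp~\cite{Berlekamp} proved \(W(p+1)>p2^{p}\) for primes \(p\), and Campos, Fox and Schildkraut~\cite{CFS} obtained \(W(k)\ge(1-o(1))k2^{k-1}\) for all \(k\). Fox and Hunter~\cite{FoxHunter} showed that van der Waerden numbers for three colors are superexponential, and a preprint of OpenAI~\cite{OpenAI} then proved \(W(k)\ge k^{\Omega(k)}\). This refutes \eqref{eq:erdos} for \(\varepsilon=1\), where a single point of each color in each progression suffices. For small \(\varepsilon\), each progression has to be split almost evenly. We know of no earlier superexponential bound for any fixed \(\varepsilon<1\).

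As for upper bounds on \(N(k,\varepsilon k)\), those known to us pass through \(W(k)\). For example, Gowers~\cite{Gowers} bounds \(W(k)\) by a tower of fixed height.

Our starting point is the work of Green~\cite{Green2022} and Hunter~\cite{Hunter2022} on the off-diagonal number \(w(3,k)\), which led to Cao's bound \(w(3,k)\ge k^{\Omega(\log k)}\)~\cite{Cao}. By adapting their torus construction, which Cao also uses, we show that \eqref{eq:erdos} fails for every \(\varepsilon\).

\begin{theorem}\label{thm:main}
There are absolute constants \(c,C>0\) such that, whenever \(k\) is sufficiently large and \(C\sqrt{k\log k}\le\ell\le k\),
\[
N(k,\ell)\ge\exp\left(\frac{c\,\ell^{4}}{k^{2}\log k}\right).
\]
\end{theorem}

Up to the logarithm, this squares the exponent given by a random coloring. The bound is superexponential as soon as \(\ell/(k^{3}\log k)^{1/4}\to\infty\); we do not decide whether \(N(k,\ell)\) is superexponential for smaller \(\ell\). At \(\ell=k\) it gives \(W(k)\ge\exp(ck^{2}/\log k)\), which also improves on~\cite{OpenAI}.

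The construction applies as well to a problem of Cohen~\cite[Problem 187]{Bloom}, which asks how long a monochromatic progression can be guaranteed in terms of its difference \(d\). Beck~\cite{Beck} found a two-coloring in which the length is at most \((1+o(1))\log_{2}d\).

\begin{theorem}\label{thm:infinite}
There are an absolute constant \(C\) and a function \(\chi:\N\to\{-1,1\}\) such that, for all \(a\ge1\), \(d\ge3\) and \(1\le k\le\log d\),
\[
\left|\sum_{j=0}^{k-1}\chi(a+jd)\right|\le C\sqrt{k}\,(\log d\log\log d)^{1/4}.
\]
In particular, for large \(d\), every monochromatic progression of difference \(d\) has length at most \(C^{2}\sqrt{\log d\log\log d}\).
\end{theorem}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:infinite}}

We follow the scheme of Green~\cite{Green2022} and Hunter~\cite{Hunter2022}, which Cao~\cite{Cao} also uses, with boxes of a different kind. The integers are mapped to a torus of high dimension. A squared Euclidean norm, as in Behrend's construction~\cite{Behrend}, shows that a progression confined to one region has an impossibly small difference. Each box then receives an independent random choice, and a union bound finishes the proof. In~\cite{Hunter2022,Cao} this choice is the radius of a shell. Here it is a sign, and the boxes partition the torus, so no Fourier estimate is needed to show that they are visited.

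A \(k\)-AP sees at most \(k\) random signs, which is too few for a union bound over superexponentially many progressions. We take the union bound over the sequences of boxes that progressions visit, and count these with a hyperplane arrangement. Counting arguments of this kind were used by Conlon and Fox~\cite{ConlonFox} and, as we understand it, in~\cite{OpenAI}. We therefore need a map under which there are few such sequences, although no progression stays in one box.

The new ingredient is a way to test a norm at many scales with few frequencies. From the dilates of a vector by \(k^{b}\) and \(k^{c}\), a bracket product detects its squared norm at the scale \(k^{-b-c}\). If \(b\) and \(c\) run over an additive basis with \(O(s)\) elements, then \(s^{2}\) scales are tested. We take squared norms twice, as in Rankin's construction~\cite{Rankin}, and each time we gain a further factor \(s\). Differences up to \(k^{\Omega(s^{4})}\) are handled in this way, while only \(k^{O(s^{2})}\) sequences of boxes occur. The count reflects the general fact that bracket polynomials come from nilmanifolds~\cite{BergelsonLeibman}, but we prove it directly.

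\subsection{The construction and its tools}\label{subsec:tools}

Let \(\T=\R/\Z\). For \(y\in\R\), write \(\{y\}=y-\lfloor y\rfloor\), let \(\langle y\rangle\) be the representative of \(y\) modulo one in \([-\frac12,\frac12)\), and put \(\|y\|_{\T}=|\langle y\rangle|\). Define
\[
\rho(y)=y-2\lfloor y\rfloor=2\{y\}-y.
\]
The floor function and \(\rho\) act on matrices entry by entry. All implied constants are absolute.

Throughout this subsection, fix an integer \(k\ge100\), an even integer \(s\) with \(6\le s\le k\), and a positive integer \(T\). Only \(T=1\) is needed for Theorem~\ref{thm:main}. Set
\[
K=k^{22},\qquad \Gamma=k^{s^{2}/2},\qquad M=k^{s^{3}/4},
\]
so that \(\Gamma^{s}=M^{2}\). Our additive basis is the standard one,
\[
B=\{0,1,\ldots,s\}\cup\{s,2s,\ldots,s^{2}\}\cup\{s^{2}-s,s^{2}-s+1,\ldots,s^{2}\}.
\]
It has at most \(3s\) elements. Division with remainder shows that \(B+B\) contains \(\{0,\ldots,s^{2}\}\), and the symmetry \(B=s^{2}-B\) gives \(B+B=\{0,\ldots,2s^{2}\}\).

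For \(n\in\Z\), put \(\nu=\lfloor n/T\rfloor\) and form the real matrices
\[
X=\left(k^{b}M^{-i}\nu\right)_{i\in[s],\,b\in B},\qquad A=\left(\Gamma^{p-1}M^{-i}\nu\right)_{p\in[s],\,i\in[s]},
\]
\[
X'=X^{\tr}\rho(X),\qquad Y=A\rho(X),\qquad Y'=Y^{\tr}\rho(Y).
\]
Reducing \(n/T\) and all entries of \(X,X',Y,Y'\) modulo one gives a point of a torus \(\T^{r}\) with \(r=O(s^{2})\). Partition \(\T^{r}\) into the \(K^{r}\) boxes that are products of intervals \([\frac{z}{K},\frac{z+1}{K})\) with \(z\in\{0,\ldots,K-1\}\), and let \(\kappa(n)\) be the box containing this point. Note that \(\kappa(n)\) depends only on \(\lfloor Kn/T\rfloor\).

We first count the sequences of boxes visited by progressions. This rests on a standard estimate.

\begin{lemma}\label{lem:regions}
Let \(R\) be a positive integer, and let \(\lambda_{1},\ldots,\lambda_{t}\) be linear forms on \(\R^{m}\) whose absolute values on \([0,1]^{m}\) are at most \(R\). Then \((\lfloor\lambda_{1}(\V{x})\rfloor,\ldots,\lfloor\lambda_{t}(\V{x})\rfloor)\) takes at most \((4tR)^{m}\) values for \(\V{x}\in[0,1]^{m}\).
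\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:regions}]
We may discard forms that are identically zero. The vector is determined by which of the inequalities \(\lambda_{i}(\V{x})\ge z\) hold, where \(i\in[t]\), \(z\in\Z\) and \(|z|\le R\). There are \(h=t(2R+1)\) of them. Choose one point for each value of the vector. If \(\delta>0\) is small enough, these points lie in different open regions of the arrangement of hyperplanes \(\lambda_{i}(\V{x})=z-\delta\). The number of regions is at most \(\sum_{i\le m}\binom{h}{i}\le(h+1)^{m}\le(4tR)^{m}\).
\end{proof}

The next bound is uniform over all starting points and all differences. It holds because the carries produced by the floor function occur only at the two ends of each matrix product, so that everything between them can be reduced modulo one.

\begin{lemma}\label{lem:patterns}
There is an absolute constant \(C_{0}\ge1\) such that, for every integer \(L\ge k\), the sequence \((\kappa(a+jd))_{0\le j<L}\) takes at most \(L^{C_{0}s^{2}}\) values as \(a\) and \(d\) range over \(\Z\).
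\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:patterns}]
Given \(a\) and \(d\), substitute \(n=a+jd\) and regard all matrices as functions of \(j\in\{0,\ldots,L-1\}\). Put
\[
\tau_{j}=\{a/T\}+j\{d/T\},\qquad u_{j}=\lfloor\tau_{j}\rfloor.
\]
Then \(n/T\equiv\tau_{j}\pmod 1\), \(0\le u_{j}<L\), and \(\nu=\lfloor a/T\rfloor+j\lfloor d/T\rfloor+u_{j}\).

By a polynomial matrix we mean a matrix of real polynomials in two variables, always evaluated at \((j,u_{j})\). Its coefficients may depend on \(a\) and \(d\). For a polynomial matrix \(G\), let \(G^{*}\) be obtained by replacing every coefficient by its fractional part. Then \(G-G^{*}\) has integer values.

Both \(X\) and \(A\) are polynomial matrices of degree at most one. Put \(U=\lfloor X^{*}\rfloor\). Since \(\{X\}=X^{*}-U\), we have \(\rho(X)=(2X^{*}-X)-2U\). Therefore
\[
X'=G_{1}+G_{2}U,\qquad Y=G_{3}+G_{4}U
\]
for polynomial matrices \(G_{1},\ldots,G_{4}\) of degree at most two. As \(U\) has integer entries, \(X'\) and \(Y\) are congruent modulo one to
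\[
\widetilde X'=G_{1}^{*}+G_{2}^{*}U,\qquad \widetilde Y=G_{3}^{*}+G_{4}^{*}U.
\]
Next put \(E=\lfloor\widetilde Y\rfloor\). Since \(\{Y\}=\widetilde Y-E\), we have
\[
\rho(Y)=(2G_{3}^{*}-G_{3})+(2G_{4}^{*}-G_{4})U-2E.
\]
Multiplying on the left by \(Y^{\tr}=G_{3}^{\tr}+U^{\tr}G_{4}^{\tr}\) gives
\[
Y'=H_{1}+H_{2}U+H_{3}E+U^{\tr}(H_{4}+H_{5}U+H_{6}E)
\]
for polynomial matrices \(H_{1},\ldots,H_{6}\) of degree at most four. As \(U\) and \(E\) have integer entries, \(Y'\) is congruent modulo one to
\[
\widetilde Y'=H_{1}^{*}+H_{2}^{*}U+H_{3}^{*}E+U^{\tr}(H_{4}^{*}+H_{5}^{*}U+H_{6}^{*}E).
\]
All these matrices have at most \(3s\) rows and at most \(3s\) columns. Hence the starred matrices have \(O(s^{2})\) coefficients in total, all in \([0,1)\). Since \(s\le k\le L\), it also follows that the entries of \(U\) and \(E\) are at most \(L^{O(1)}\).

We now record, for all \(0\le j<L\), the following data in four rounds:
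\[
\text{(1) }\lfloor K\tau_{j}\rfloor,\qquad
\text{(2) }\lfloor KX^{*}\rfloor,\qquad
\text{(3) }\lfloor K\widetilde X'\rfloor\text{ and }\lfloor K\widetilde Y\rfloor,\qquad
\text{(4) }\lfloor K\widetilde Y'\rfloor.
\]
The first three rounds determine all values of \(u_{j}\), \(U\) and \(E\), respectively. Once the earlier records are fixed, each round therefore records the integer parts of \(O(s^{2}L)\) fixed linear forms in \(O(s^{2})\) variables from \([0,1)\). The variables are \(\{a/T\}\) and \(\{d/T\}\) in the first round, and the coefficients of the starred matrices in the other rounds. Since \(K\le L^{22}\), these forms are bounded by \(L^{O(1)}\) on the unit cube. By Lemma~\ref{lem:regions}, each round has at most \(L^{O(s^{2})}\) outcomes given the earlier ones. The records modulo \(K\) determine every \(\kappa(a+jd)\), and the lemma follows.
\end{proof}

It remains to show that a progression visits no box five times. For the next two lemmas, fix a set \(J\subseteq\{0,\ldots,k-1\}\) with \(|J|=5\), and put
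\[
\Delta=\prod_{\substack{j,j'\in J\\ j<j'}}(j'-j),\qquad\text{so that}\qquad 1\le\Delta<k^{10}.
\]
For \(1\le e\le4\) and \(f\in\R\), say that \(F:J\to\R\) has \emph{type} \((e,f)\) if \(F(j)-fj^{e}\) agrees on \(J\) with a real polynomial of degree less than \(e\). We allow \(f=0\). If \(e+e'\le4\), then a product of functions of types \((e,f)\) and \((e',f')\) has type \((e+e',ff')\). Call \(F\) \emph{flat} if the five fractional parts \(\{F(j)\}\) lie in a real interval of length \(1/K\).

\begin{lemma}\label{lem:lift}
If \(F\) is flat and has type \((e,f)\), then \(\|\Delta f\|_{\T}\le5k^{-12}\), and \(\{F\}\) has type \((e,\langle\Delta f\rangle/\Delta)\).
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:lift}]
For \(G:J\to\R\) and \(I\subseteq J\) with \(|I|=e+1\), consider the divided difference
\[
\partial_{I}G=\sum_{j\in I}\frac{G(j)}{\prod_{j'\in I\setminus\{j\}}(j-j')}.
\]
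It is the coefficient of \(j^{e}\) in the polynomial of degree at most \(e\) that interpolates \(G\) on \(I\). Such a polynomial is determined by this coefficient and \(e\) of its values. Hence \(G\) has type \((e,g)\) if and only if \(\partial_{I}G=g\) for every such \(I\).

Each denominator above divides \(\Delta\), so \(\Delta\,\partial_{I}\lfloor F\rfloor\) is an integer, and \(\Delta\,\partial_{I}\{F\}\equiv\Delta f\pmod1\). Since \(\partial_{I}\) vanishes on constants, flatness gives \(|\Delta\,\partial_{I}\{F\}|\le5\Delta/K\le5k^{-12}<\frac12\). Thus \(\Delta\,\partial_{I}\{F\}=\langle\Delta f\rangle\) for every \(I\), which proves both assertions.
\end{proof}

The following lemma takes the place of the parallelogram identity in~\cite{Hunter2022,Cao}. We will apply it to \(X\) and then to \(Y\).

\begin{lemma}\label{lem:norm}
Let \(e\in\{1,2\}\), and let \(F=(F_{i,b})_{i\in[s],\,b\in B}\) be a matrix of functions on \(J\) in which \(F_{i,b}\) has type \((e,k^{b}f_{i})\). Suppose that all entries of \(F\) and of \(F^{\tr}\rho(F)\) are flat. Write \(\Delta f_{i}=m_{i}+v_{i}\), where \(v_{i}=\langle\Delta f_{i}\rangle\) and \(m_{i}\in\Z\). Then
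\begin{enumerate}
\item[\textup{(1)}] \(\|\V{v}\|_{2}<\frac12k^{-s^{2}}\).
\item[\textup{(2)}] For all \(i\in[s]\) and \(b\in B\), the function \(\rho(F_{i,b})\) has type \((e,k^{b}(v_{i}-m_{i})/\Delta)\).
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:norm}]
Call \(c\in B\) \emph{good} if \(k^{c}\|\V{v}\|_{2}<\frac12\).

\begin{claim}\label{claim:good}
If \(c\) is good, then \(\rho(F_{i,c})\) has type \((e,k^{c}(v_{i}-m_{i})/\Delta)\) for every \(i\), and \(\bigl\|k^{b+c}\|\V{v}\|_{2}^{2}\bigr\|_{\T}\le5k^{-2}\) for every \(b\in B\).
\end{claim}

\begin{poc}
As \(c\) is good, \(\langle\Delta k^{c}f_{i}\rangle=k^{c}v_{i}\). By Lemma~\ref{lem:lift}, \(\{F_{i,c}\}\) has type \((e,k^{c}v_{i}/\Delta)\). The first assertion now follows from \(\rho(y)=2\{y\}-y\).

The \((b,c)\) entry of \(F^{\tr}\rho(F)\) is \(\sum_{i}F_{i,b}\,\rho(F_{i,c})\). It therefore has type \((2e,g)\), where
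\[
g=\frac{k^{b+c}}{\Delta^{2}}\sum_{i=1}^{s}(v_{i}+m_{i})(v_{i}-m_{i})=\frac{k^{b+c}}{\Delta^{2}}\left(\|\V{v}\|_{2}^{2}-\|\V{m}\|_{2}^{2}\right).
\]
This entry is flat, so Lemma~\ref{lem:lift} gives \(\|\Delta^{2}g\|_{\T}\le\Delta\|\Delta g\|_{\T}\le5k^{-2}\). The second assertion follows because \(k^{b+c}\|\V{m}\|_{2}^{2}\) is an integer.
\end{poc}

We show by induction that \(k^{t}\|\V{v}\|_{2}^{2}<\frac14\) for \(0\le t\le2s^{2}\). Lemma~\ref{lem:lift} applied to \(F_{i,0}\) gives \(|v_{i}|\le5k^{-12}\), which settles \(t=0\) since \(s\le k\). Suppose that the inequality holds for some \(t<2s^{2}\), and write \(t=b+c\) with \(b,c\in B\) and \(c\le b\). Then \(k^{2c}\|\V{v}\|_{2}^{2}<\frac14\), so \(c\) is good. The number \(k^{t}\|\V{v}\|_{2}^{2}\) lies in \([0,\frac14)\), and by Claim~\ref{claim:good} it is within \(5k^{-2}\) of an integer. It is therefore at most \(5k^{-2}\), and \(k^{t+1}\|\V{v}\|_{2}^{2}\le5/k<\frac14\).

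The case \(t=2s^{2}\) is (1). It shows that every element of \(B\) is good, so (2) follows from Claim~\ref{claim:good}.
\end{proof}

We can now prove the second property of the map \(\kappa\).

\begin{lemma}\label{lem:spread}
Let \(a,d\in\Z\) with \(T\le d\le Tk^{s^{4}/5}\). Then no box occurs more than four times in the sequence \((\kappa(a+jd))_{0\le j<k}\).
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:spread}]
Suppose that \(\kappa(a+jd)\) is constant on a set \(J\) of five indices, and define \(\Delta\) as above. Substitute \(n=a+jd\). Then \(n/T\) and all entries of \(X,X',Y,Y'\) are flat functions on \(J\).

The function \(n/T\) has type \((1,d/T)\). By Lemma~\ref{lem:lift}, \(\nu=n/T-\{n/T\}\) has type \((1,q/\Delta)\), where \(q\) is the integer nearest to \(\Delta d/T\). Since \(s\ge6\),
\[
1\le q\le k^{10+s^{4}/5}+1<k^{s^{4}/4}=M^{s}.
\]
For \(i\in[s]\), write \(qM^{-i}=m_{i}+v_{i}\) with \(v_{i}=\langle qM^{-i}\rangle\). Take the least \(i\in[s]\) for which \(M^{i}\) does not divide \(q\). Then \(qM^{-i}\) is a multiple of \(1/M\) but not an integer, so
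\begin{equation}\label{eq:lower}
\|\V{v}\|_{2}^{2}\ge M^{-2}=\Gamma^{-s}.
\end{equation}

The entry \(X_{i,b}\) has type \((1,k^{b}(m_{i}+v_{i})/\Delta)\). Lemma~\ref{lem:norm} with \(F=X\) shows that \(\|\V{v}\|_{2}^{2}<\frac12\) and that \(\rho(X_{i,b})\) has type \((1,k^{b}(v_{i}-m_{i})/\Delta)\). The entry \(A_{p,i}\) has type \((1,\Gamma^{p-1}(v_{i}+m_{i})/\Delta)\). Consequently \(Y_{p,b}=\sum_{i}A_{p,i}\,\rho(X_{i,b})\) has type \((2,k^{b}f_{p})\), where
\[
f_{p}=\frac{\Gamma^{p-1}}{\Delta^{2}}\left(\|\V{v}\|_{2}^{2}-\|\V{m}\|_{2}^{2}\right).
\]
We may thus apply Lemma~\ref{lem:norm} again with \(F=Y\), and we obtain \(\|\Delta f_{p}\|_{\T}<\frac12k^{-s^{2}}\). Multiplying by \(\Delta\) and discarding the integer \(\Gamma^{p-1}\|\V{m}\|_{2}^{2}\) gives
\[
\bigl\|\Gamma^{p-1}\|\V{v}\|_{2}^{2}\bigr\|_{\T}<\frac12k^{10-s^{2}}\le\frac{1}{2\Gamma}\qquad\text{for every }p\in[s].
\]
So for each \(p\in[s]\), the inequality \(\Gamma^{p-1}\|\V{v}\|_{2}^{2}<\frac12\) implies \(\Gamma^{p}\|\V{v}\|_{2}^{2}<\frac12\). Starting from \(\|\V{v}\|_{2}^{2}<\frac12\), we reach \(\Gamma^{s}\|\V{v}\|_{2}^{2}<\frac12\), which contradicts \eqref{eq:lower}.
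\end{proof}

\subsection{Completion of the proofs}\label{subsec:completion}

We use Hoeffding's inequality in the following form. Let \(\sigma(\beta)\) be independent uniform signs indexed by the boxes \(\beta\). Let \(\beta_{1},\ldots,\beta_{k}\) be a fixed sequence in which no box occurs more than four times, and fix \(\eta_{1},\ldots,\eta_{k}\in\{-1,1\}\). After equal boxes are collected in \(\sum_{j}\eta_{j}\sigma(\beta_{j})\), the squares of the coefficients sum to at most \(4k\). Hence, for \(x>0\),
\begin{equation}\label{eq:hoeffding}
\Prob\left(\left|\sum_{j=1}^{k}\eta_{j}\sigma(\beta_{j})\right|\ge x\right)\le2\exp\left(-\frac{x^{2}}{8k}\right).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let \(C_{0}\) be as in Lemma~\ref{lem:patterns}, and take \(C=24\sqrt{C_{0}}\). Let \(s\) be the largest even integer with
\[
C_{0}s^{2}\log k\le\frac{\ell^{2}}{16k}.
\]
The assumption \(C\sqrt{k\log k}\le\ell\le k\) gives \(6\le s\le k\). Since \(2s\) violates the inequality, we have \(s^{2}\ge\ell^{2}/(64C_{0}k\log k)\).

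Construct \(\kappa\) with these \(k\) and \(s\) and with \(T=1\). Give each box \(\beta\) an independent uniform sign \(\sigma(\beta)\), and put \(\chi(n)=\sigma(\kappa(n))\). The sum of \(\chi\) over a \(k\)-AP is determined by the signs and by its sequence of boxes. The \(k\)-APs with difference at most \(k^{s^{4}/5}\) give at most \(k^{C_{0}s^{2}}\) sequences by Lemma~\ref{lem:patterns}, and \eqref{eq:hoeffding} applies to each of them by Lemma~\ref{lem:spread}. The probability that some such progression has a sum of absolute value at least \(\ell\) is therefore at most
\[
2k^{C_{0}s^{2}}\exp\left(-\frac{\ell^{2}}{8k}\right)\le2\exp\left(-\frac{\ell^{2}}{16k}\right)<1.
\]
Fix signs for which this does not happen, and restrict \(\chi\) to the positive integers up to \(k^{s^{4}/5}\). This shows that
\[
N(k,\ell)\ge k^{s^{4}/5}\ge\exp\left(\frac{\ell^{4}}{5(64C_{0})^{2}k^{2}\log k}\right).\qedhere
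\]
\end{proof}

For the second theorem, we multiply colorings that serve different ranges of \(d\). The parameter \(T\) makes those intended for large differences constant on long intervals.

\begin{proof}[Proof of Theorem~\ref{thm:infinite}]
Fix a sufficiently large integer \(i_{0}\). For \(i\ge i_{0}\), let \(\kappa_{i}\) be the map of Section~\ref{subsec:tools} with parameters
\[
s_{i}=2^{i},\qquad k_{i}=32^{i},\qquad T_{i}=2^{(i-1)16^{i-1}}.
\]
Let \(\mathcal P_{i}\) be the family of progressions with at most \(k_{i}\) terms and with difference in \([T_{i},T_{i+1})\). As \(T_{i+1}=k_{i}^{s_{i}^{4}/5}\), Lemma~\ref{lem:spread} shows that \(\kappa_{i}\) takes each value at most four times on each member of \(\mathcal P_{i}\).

The map \(\kappa_{i}\) is constant on the intervals \([zD_{i},(z+1)D_{i})\), where \(z\in\Z\) and \(D_{i}=T_{i}/k_{i}^{22}\). Since \(i_{0}\) is large, the \(D_{i}\) are increasing powers of two, and \(D_{i+2}\ge k_{i}T_{i+1}\). Choose independent uniform signs \(\sigma_{i}(\beta)\) for all \(i\ge i_{0}\) and all boxes \(\beta\) of the \(i\)-th torus, and define
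\[
\chi(n)=\prod_{h\ge i_{0}}\sigma_{h}(\kappa_{h}(n))\,\sigma_{h}(\kappa_{h}(0)),\qquad
\chi_{i}(n)=\prod_{h=i_{0}}^{i+1}\sigma_{h}(\kappa_{h}(n)).
\]
The first product is well defined for \(n\in\N\), because its \(h\)-th factor equals one when \(D_{h}>n\).

\begin{claim}\label{claim:levels}
There is an absolute constant \(C_{1}\) such that, with positive probability,
\[
\left|\sum_{n\in P}\chi_{i}(n)\right|\le4\sqrt{C_{1}i4^{i}|P|}\qquad\text{for all }i\ge i_{0}\text{ and all }P\in\mathcal P_{i}.
\]
\end{claim}

\begin{poc}
For \(P\in\mathcal P_{i}\), record its length and its sequences of boxes under \(\kappa_{i_{0}},\ldots,\kappa_{i+1}\). By Lemma~\ref{lem:patterns} with \(L=k_{i+1}\), the number of records is at most
\[
k_{i}\prod_{h=i_{0}}^{i+1}k_{i+1}^{C_{0}4^{h}}\le\exp(C_{1}i4^{i})
\]
for an absolute constant \(C_{1}\ge1\). Fix a record and condition on all \(\sigma_{h}\) with \(h\ne i\). By \eqref{eq:hoeffding}, the required bound fails for this record with probability at most \(2\exp(-2C_{1}i4^{i})\). The total probability of failure is at most \(\sum_{i\ge i_{0}}2\exp(-C_{1}i4^{i})<1\).
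\end{poc}

Fix signs as in Claim~\ref{claim:levels}, and let \(P\subseteq\N\) be a \(k\)-AP of difference \(d\ge3\) with \(k\le\log d\). If \(d<T_{i_{0}}\), then \(k\) is bounded, and the theorem holds for \(P\) once \(C\) is large. Otherwise choose \(i\ge i_{0}\) with \(T_{i}\le d<T_{i+1}\). Then \(k\le i16^{i}\le k_{i}\), so \(P\in\mathcal P_{i}\).

The diameter of \(P\) is less than \(k_{i}T_{i+1}\le D_{i+2}\). The intervals \([zD_{i+2},(z+1)D_{i+2})\) therefore cut \(P\) into at most two members of \(\mathcal P_{i}\). On each of them, every \(\kappa_{h}\) with \(h\ge i+2\) is constant, so \(\chi\) equals \(\chi_{i}\) up to a fixed sign. Hence
\[
\left|\sum_{n\in P}\chi(n)\right|\le8\sqrt{C_{1}i4^{i}k}.
\]
Since \(\log d=\Theta(i16^{i})\) and \(\log\log d=\Theta(i)\), we have \(i4^{i}=\Theta(\sqrt{\log d\log\log d})\), and the stated estimate follows. For large \(d\), it applies with \(k=\lfloor C^{2}\sqrt{\log d\log\log d}\rfloor+1\) and shows that no progression of this length and difference \(d\) is monochromatic.
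\end{proof}

\end{document}
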